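\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\N}{\mathrm{N}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

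\title{A first moment of cyclotomic twists of Bianchi $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $PGL_2$ over an imaginary quadratic field. We evaluate with a power saving the first moment, weighted by squares of Gauss sums, of the central values of the twists of $\pi$ by Dirichlet characters of conductor $p^k$. This is the non-split analogue of the second moment of twisted modular $L$-functions. The main term vanishes unless $\pi$ is a base change, and the same saving holds on a single Galois orbit of characters.
\end{abstract}

\maketitle

\section{Introduction}
The twists of an $L$-function of degree four by the Dirichlet characters modulo $q$ form a family of size about $q$ and conductor about $q^4$. At a single modulus, the known asymptotic formulas for averages of such central values concern $L$-functions that factor into pieces of smaller degree, and their proofs use the factorization.

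In this paper we treat $L$-functions of degree four that do not factor, namely those of cusp forms on $GL_2$ over an imaginary quadratic field, with $q$ a power of a fixed prime. The moment reduces to an equidistribution problem in which mean-square estimates save exactly nothing. We get past this point with an $L^4$-estimate for averages over $p$-adic circles.

\subsection{Background}
Young \cite{Y} evaluated the fourth moment of Dirichlet $L$-functions to a prime modulus with a power-saving error term. For Hecke cusp forms $f_1,f_2$ of level one, the corresponding average is
\begin{equation}\label{eq:split}
\E_{\chi}\,L(1/2,f_1\otimes\chi)L(1/2,f_2\otimes\overline{\chi}),
\end{equation}
where $\chi$ runs over the primitive characters modulo $q$. A power saving was obtained by Blomer and Mili\'cevi\'c \cite{BMil} for factorable $q$, including high prime powers. For prime $q$ it was obtained by Kowalski, Michel and Sawin \cite{KMS}, following \cite{BFKMM}. Blomer, Burungale, Michel and Min \cite{BBMM} evaluated the second moment over a Galois orbit of characters modulo $p^k$. They use the method of \cite{BMic}, which saves a power of $\log q$.

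Let $\tau(\chi)$ denote the Gauss sum. By the functional equation for $f_2$, the summand in \eqref{eq:split} equals, up to sign,
\[
\frac{\tau(\overline{\chi})^2}{q}\,L(1/2,f_1\otimes\chi)L(1/2,f_2\otimes\chi).
\]
Thus \eqref{eq:split} is a weighted first moment for $GL_2$ over the algebra $\Q\times\Q$, and one can pose the same problem over a quadratic field. The tools of \cite{BMil,KMS} are shifted convolution sums and bilinear forms in Kloosterman sums. Both rest on having one variable for $f_1$ and another for $f_2$, and over a field there is no such splitting. Indeed, a cusp form that is not a base change induces to a cuspidal representation of $GL_4$ over $\Q$.

For cuspidal representations of $GL_4$, Radziwi\l\l{} and Yang \cite{RY} proved the existence of non-vanishing twists by averaging also over the modulus. We know of no earlier power-saving evaluation of a first moment of their central values at a single modulus, with or without Gauss sums.

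\subsection{Statement of the results}
Let $K$ be an imaginary quadratic field with ring of integers $\OO$, discriminant $d_K$, quadratic character $\eta$ and non-trivial automorphism $\sigma$. Let $\pi$ be a cuspidal automorphic representation of $PGL_2(\A_K)$, and let $p$ be an odd prime at which $K$ and $\pi$ are unramified. Write
\[
L(s,\pi)=\sum_{\mathfrak a}\frac{\lambda(\mathfrak a)}{\N\mathfrak a^{s}}=\sum_{m\geq1}\frac{\lambda_\pi(m)}{m^s},\qquad L(s,\pi\otimes\chi)=\sum_{m\geq1}\frac{\lambda_\pi(m)\chi(m)}{m^s}.
\]
For $q=p^k$ with $k\geq2$, and $b\in\Z_p^\times$, we consider the moment
\[
\mathcal M(q,b)\coloneqq\E_{\chi}\,\frac{\tau(\overline{\chi})^2}{q}\,\chi(b)L(1/2,\pi\otimes\chi)
\]
over the primitive characters modulo $q$. Throughout, $\delta\coloneqq10^{-6}$.

\begin{theorem}\label{thm:main}
Let $b\in\Z_p^\times$ be algebraic over $\Q$. Then
\[
\mathcal M(q,b)=\MT+O_{\pi,p,b}(q^{-\delta}),
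\]
where $\MT$ depends only on $\pi$, $p$, $b$ and the sign $\eta(q)$. One has $\MT=0$ unless $b\in\Q$ and $\pi\simeq\pi^\sigma$.
\end{theorem}

The proof also gives cancellation in sums of any given length.

\begin{theorem}\label{thm:sums}
Let $b\in\Z_p^\times$ be algebraic over $\Q$, and suppose that $b\notin\Q$ or $\pi\not\simeq\pi^\sigma$. For $V\in C_c^\infty(\R_{>0})$ one has, uniformly in $X>0$,
\[
\sum_{m\geq1}\lambda_\pi(m)\frac{S(bm,1;q)}{\sqrt q}V\Big(\frac mX\Big)\ll_{\pi,p,b,V}(qX)^{1/2}q^{-\delta}.
\]
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item[(i)] The Lindel\"of hypothesis applied termwise gives $\mathcal M(q,b)\ll q^\eps$, and the boundedness of cusp forms gives $\mathcal M(q,b)\ll\log q$. Theorem \ref{thm:sums} is non-trivial for $X>q^{1-2\delta}$, which is below the P\'olya--Vinogradov range for the bilinear forms of the split case. We have not tried to optimize $\delta$.

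\item[(ii)] Let $\psi$ be a character of $\mu_{p-1}\subset\Z_p^\times$. The average over those $\chi$ that restrict to $\psi$ equals $\sum_{\omega\in\mu_{p-1}}\overline{\psi}(\omega)\mathcal M(q,b\omega)$, so Theorem \ref{thm:main} evaluates it with the same error term. For $\psi=1$ these $\chi$ form the Galois orbit of characters of conductor $q$ and $p$-power order. This is why we allow irrational $b$. For such $b$ the implied constants are ineffective, because we use the subspace theorem.

\item[(iii)] If $\pi$ has conductor $\mathfrak n$, the root number of $\pi\otimes\chi$ is $\epsilon(\pi)\chi(\N\mathfrak n)\tau(\chi)^4q^{-2}$. Choose $b$ with $b^2\N\mathfrak n\in\mu_{p-1}$. On the Galois orbit in (ii), our summand is then a fixed constant times a real number, the analogue of Hardy's function. Its mean is $O(q^{-\delta})$ when $\pi$ is not a base change.

\item[(iv)] The constant $\MT$ is an integral of the quaternionic periods \eqref{eq:period}. When $\pi$ is a base change, the moment takes the shape \eqref{eq:split}, and we expect $\MT\neq0$ for suitable $b$. We do not compute it here.

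\item[(v)] Our results do not give non-vanishing of $L(1/2,\pi\otimes\chi)$. For that one would want the moment without Gauss sums, which remains open, as does the case of prime $q$.

\item[(vi)] The argument of Section \ref{sec:bounding} is a variant of Linnik's ergodic method as developed in \cite{EMV}. The incidence geometry of circles also plays a role in the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW}. An $S$-arithmetic extension of that theorem appears in \cite{LMY}, and may give another route to Proposition \ref{prop:combined}. We use neither result.
\end{enumerate}
\end{remark}

\subsection{Overview of the proof}
The proof runs as follows.
\begin{enumerate}
\item[Section \ref{sec:setup}:] We express the moment through averages of a cusp form over the points $z/q$ with $\N z\equiv b\pmod q$, taken at a height $Y/q$.
\item[Section \ref{sec:closed}:] For rational $b$ and small $Y$, these points equidistribute in a fixed closed orbit. This produces the main term.
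\item[Section \ref{sec:circles}:] We show that an oscillating function on $\OO/R\OO$ has a large average on at most a proportion of about $R^{-5/4}$ of all circles. Parseval's identity gives only $R^{-1}$.
\item[Section \ref{sec:counting}:] We count Hermitian matrices of given determinant in a residue class modulo $R$.
\item[Section \ref{sec:bounding}:] We group our points into circles modulo a small divisor $R$ of $q$, each described by a Hermitian matrix. Comparing these matrices with all matrices of the same determinant costs a factor of about $R$, which Section \ref{sec:circles} more than repays.
\item[Section \ref{sec:completing}:] We choose the determinant by Diophantine approximation to $b$, and deduce both theorems.
\end{enumerate}

\subsection{Notation}
We write $e_c(x)\coloneqq\exp(2\pi ix/c)$, and $S(m,m';c)$ for the Kloosterman sum. The symbol $\E$ denotes an average. The norm, trace and different of $K$ are $\N$, $\Tr$ and $\mathfrak d$. Put $\OO_p\coloneqq\OO\otimes\Z_p=\Z_p\oplus\iota\Z_p$, where $\iota\coloneqq\sqrt{d_K}$, and $\Theta\coloneqq\{\theta\in\OO_p:\N\theta=1\}$. The norm maps $\OO_p^\times$ onto $\Z_p^\times$. An element of $\OO_p$, or of one of its quotients, is \emph{primitive} if it is not divisible by $p$. We set
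\[
n(x)\coloneqq\mat1x01,\qquad a(y)\coloneqq\mat y001,\qquad w\coloneqq\mat0{-1}10,
\]
and a subscript $\infty$ or $p$ places a matrix in that component of $PGL_2(\A_K)$. The group $\Gamma_0(M)$ is the usual subgroup of $SL_2(\OO)$. For a group $\mathbf G$ over $\Q$, we give $[\mathbf G]\coloneqq\mathbf G(\Q)\backslash\mathbf G(\A)$ its invariant probability measure. Implied constants may depend on $K$, $p$, $\eps$ and all fixed forms and weights. We may and do assume that $k$ is large.

\section{Set-up}\label{sec:setup}

\subsection{Exponential sums over conics}
For $\nu\in\OO$ define
\[
G(\nu,m;c)\coloneqq\sum_{\substack{z\in\OO/c\OO\\ \N z\equiv m\ (\mathrm{mod}\ c)}}e_c(\Tr\nu z).
\]

\begin{lemma}\label{lem:conic}
If $(c,2d_K)=1$, then $G(\nu,m;c)\ll c^{1/2+\eps}(c,\N\nu)^{1/2}$. If $Q>1$ is a power of $p$, $p\nmid m$ and $\nu$ is primitive, then
\begin{equation}\label{eq:conic}
G(\nu,m;Q)=\eta(Q)S(m\N\nu,1;Q)\ll Q^{1/2}.
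\end{equation}
\end{lemma}

\begin{proof}
For $(t,c)=1$ one has $\sum_ze_c(t\N z)=\eta(c)c$. Detecting the congruence with additive characters and completing the square, we find
\[
G(\nu,m;c)=\sum_{d\mid c,\ d\mid\nu}d\,\eta(c/d)S(m,\N(\nu/d);c/d).
\]
Both claims follow from Weil's bound.
\end{proof}

For $p\nmid m$, the congruence $\N z\equiv m\pmod Q$ has $Q(1-\eta(p)/p)$ solutions, and each has $p$ lifts to a solution modulo $pQ$. Since $k\geq2$, we also have
\begin{equation}\label{eq:mellin}
S(m,1;q)=\Big(1-\frac1p\Big)\E_\chi\,\tau(\overline{\chi})^2\chi(m)\qquad(m\in\Z_p),
\end{equation}
with $\chi$ primitive. In particular $S(m,1;q)$ vanishes when $p\mid m$, and has mean zero as $m$ runs over a class modulo $q/p$.

\subsection{Toric periods}
Call a smooth vector $f\in\pi$ \emph{admissible} if it is fixed by $GL_2(\OO_p)$, by $a(\widehat{\OO}^\times)$, and by $a(y)_\infty$ for $|y|=1$. Let $f^\flat$ be the vector obtained from $f$ by restricting its Kirillov function at $p$ to $\OO_p^\times$. By the Hecke relations, $f^\flat$ is fixed by the matrices in $GL_2(\OO_p)$ whose lower left entry is divisible by $p^2$.

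Let $\mathbf T$ be the torus of elements of norm one in $K$. For $Y>0$ and $\beta\in\OO_p^\times$ with $\N\beta=b$, put
\[
I(f;b,Y)\coloneqq\int_{[\mathbf T]}f\big(a(t)\,a(Y/q)_\infty\,n(\beta/q)_p\big)\,dt,
\]
and define $I(f^\flat;b,Y)$ in the same way. Neither depends on the choice of $\beta$. The space $[\mathbf T]$ is a finite union of orbits of $\mathbf T(\R)\mathbf T(\widehat\Z)$. By weak approximation, we may choose representatives $t_j$ that are trivial at $\infty$ and $p$.

Fix $V\in C_c^\infty(\R_{>0})$, and set
\[
\mathcal S(X)\coloneqq\frac1{q\sqrt X}\sum_{m\geq1}\lambda_\pi(m)S(bm,1;q)V(m/X).
\]

\begin{lemma}\label{lem:unfold}
There are finitely many admissible vectors $f_i$ and positive rationals $\kappa_i\in\Z_p^\times$, independent of $q,b,X$, such that
\[
\mathcal S(X)=\eta(q)\frac{1-\eta(p)/p}{|\OO^\times|}\sum_iI\big(f_i^\flat;b\kappa_i,q\sqrt{\kappa_i/X}\big).
\]
\end{lemma}

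\begin{proof}
Let $f$ be the pure tensor that is a newvector at each finite place and has Kirillov function $y\mapsto|y|V(|y|^2)$ at infinity. Let $c_i$ be finite ideles, trivial at $p$, that represent the ideal classes. Put $f_i\coloneqq\pi(a(c_i))f$ and $\kappa_i\coloneqq\N(c_i\mathfrak d)$. For $t\in\mathbf T(\A)$ with $t_p\in\Theta$, and with $f$ suitably scaled, the Whittaker expansion reads
\[
f_i^\flat\big(a(t)a(y)_\infty n(\beta/q)_p\big)=\frac y{\sqrt{\kappa_i}}\sum_{\nu\in K\cap\OO_p^\times}\lambda(\nu tc_i\mathfrak d)V(y^2\N\nu)\,e_q(-\Tr\nu t_p\beta).
\]
Take $\N\beta=b\kappa_i$ and $y=\sqrt{\kappa_i/X}$, and average over $t_p$ using \eqref{eq:conic}. The ideal $\nu tc_i\mathfrak d$ has norm $\kappa_i\N\nu$. As $i$ and $\nu$ vary, each integral ideal prime to $p$ occurs $|\OO^\times|$ times.
\end{proof}

The next lemma reduces matters to $Y\geq1$.

\begin{lemma}\label{lem:reflect}
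Let $f$ be admissible, and let $\widetilde f$ be its translate by $w$ at all places not above $p$. Then $\widetilde f$ is admissible, and $I(f^\flat;b,Y)=I(\widetilde f^\flat;1/b,1/Y)$.
\end{lemma}

\begin{proof}
The first claim holds because $w$ normalizes the diagonal torus. In $PGL_2$ one has $wn(x)=a(x^{-2})n(-x)\smat10{1/x}1$. Multiplying the argument of $f$ on the left by the rational matrix $a(q^{-2})w$ therefore gives $I(f;b,Y)=I(\widetilde f;1/b,1/Y)$.

In the Kirillov model at $p$, the operator $\int_\Theta n(\theta\beta/q)\,d\theta$ is multiplication by a constant multiple of $G(\nu,b;q)$. If $p\mid\nu$, this depends only on $b$ modulo $q/p$. For primitive $\nu$ it is described by \eqref{eq:conic} and \eqref{eq:mellin}. Hence
\[
I(f^\flat;b,Y)=I(f;b,Y)-\E_{u\ (\mathrm{mod}\ p)}I(f;b+uq/p,Y).
\]
Inversion permutes the invertible classes modulo $q/p$, so the lemma follows.
\end{proof}

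\subsection{Passing to a Bianchi group}
By a \emph{test function} we mean a smooth function $\phi$ on $\Gamma_0(M)\backslash PGL_2(\C)$, for some multiple $M$ of $p$, that is bounded together with all its left-invariant derivatives and satisfies
\begin{equation}\label{eq:depleted}
\sum_{v\in\OO/p\OO}\phi(n(v/p)g)=0\qquad\text{for all }g.
\end{equation}
For such $\phi$, put
\[
J(\phi;b,Y)\coloneqq\E_{z}\,\phi\big(n(z/q)a(Y/q)\big),
\]
where $z$ runs over the solutions of $\N z\equiv b\pmod q$.

\begin{lemma}\label{lem:classical}
Let $f$ be admissible. There are an integer $l\geq1$ prime to $p$ and finitely many test functions $\phi_j$, independent of $q,b,Y$, such that $I(f^\flat;b,Y)=\E_jJ(\phi_j;b/l^2,Y/l)$.
\end{lemma}

\begin{proof}
Let $F_j$ be the translate of $f^\flat$ by $a(t_j/l)$ at the finite places not above $p$. If $l$ is sufficiently divisible, each $F_j$ is fixed by $n(\widehat\OO)$. It is also fixed by the diagonal units and by an open subgroup. Hence its restriction $\phi_j$ to $PGL_2(\C)$ is left-invariant under some $\Gamma_0(M)$. Smooth cusp forms have bounded derivatives, and \eqref{eq:depleted} holds by the definition of $f^\flat$. Now multiply the argument of $f^\flat$ on the left by $a(1/l)$, and use
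\[
F_j\big(a(y)_\infty n(x/q)_p\big)=\phi_j\big(n(z/q)a(y)\big)\qquad(z\in\OO,\ z\equiv-x\ (\mathrm{mod}\ q)).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:high}
For a test function $\phi$, one has $J(\phi;b,Y)\ll q^{1/2}/Y$.
\end{lemma}

\begin{proof}
Let $y=Y/q$, and let $c(\nu)$, for $\nu\in\mathfrak d^{-1}$, be the Fourier coefficients of $x\mapsto\phi(n(x)a(y))$ on $\C/\OO$. They vanish for $p\mid\nu$ by \eqref{eq:depleted}. The derivatives of order $j$ of this function are $O(y^{-j})$, so $\sum_\nu|c(\nu)|^2(1+|\nu|y)^4\ll1$. By Cauchy--Schwarz, $\sum_{\nu\neq0}|c(\nu)|\ll1/y$. It remains to apply \eqref{eq:conic}.
\end{proof}

\section{Evaluating the contribution of a closed orbit}\label{sec:closed}
In this section $b$ is a fixed rational number in $\Z_p^\times$, and $f$ is admissible. Consider the quaternion algebra
\[
\mathbb B\coloneqq\Big\{\mat u{b\overline v}v{\overline u}:u,v\in K\Big\}
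\]
over $\Q$, and the group $\mathbf H\coloneqq\mathbb B^\times/\mathbb G_m$. By Hilbert's Theorem 90, the matrices $\diag(u,\overline u)$ give a copy of $a(\mathbf T)$ in $\mathbf H$. Let $g_0\coloneqq\smat1{-\beta}1{\beta}^{-1}\in GL_2(\OO_p)$, and define
\begin{equation}\label{eq:period}
\mathcal P_\pm(Y)\coloneqq\int_{[\mathbf H]}\Phi(h)\big(1\pm\eta(\det h)\big)\,dh,\qquad\Phi(h)\coloneqq f^\flat\big(h\,a(Y)_\infty\,g_0\big).
\end{equation}
Here $\eta$ is viewed as an idele class character.

\begin{prop}\label{prop:closed}
For $Y\geq1$, one has $I(f^\flat;b,Y)=\mathcal P_{\eta(q)}(Y)+O_b(Yq^{-1/16})$.
\end{prop}

\begin{proof}
We use Margulis' thickening argument. Direct calculation gives
\begin{gather*}
n(\beta)a(q)=g_0a(q)\mat10q{2\beta},\qquad g_0^{-1}\mat u00{\overline u}g_0=\frac12\mat{u+\overline u}{u-\overline u}{u-\overline u}{u+\overline u},\\
h_q\coloneqq g_0a(q)g_0^{-1}=\frac12\mat{1+q}{(1-q)\beta}{(1-q)/\beta}{1+q}\in\mathbf H(\Q_p).
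\end{gather*}
Multiplying the argument of $f^\flat$ on the left by the rational matrix $a(q)$, we obtain
\[
I(f^\flat;b,Y)=\int_{[\mathbf T]}\Phi(a(t)h_q)\,dt.
\]
The same formulas show that $g_0^{-1}(\mathbb B\otimes\Q_p)g_0$ consists of the matrices $\smat{x_1}{\iota x_2}{\iota x_3}{x_4}$ with $x_i\in\Q_p$.

Let $\mathcal K_p\subset\mathbf H(\Q_p)$ be the image of the group of matrices congruent to $1$ modulo $p^2$. Taking $u=1+\iota x_2/x_4$, we see that each element of $\mathcal K_p$ is the product of an element of $a(\Theta)$ and a matrix $g_0xg_0^{-1}$, with $x\equiv1\pmod{p^2}$ lower triangular. The matrix $a(q)^{-1}xa(q)$ fixes $f^\flat$. So the last integral is unchanged if an element of $\mathcal K_p$ is inserted in front of $h_q$. The same is true for a small open compact subgroup $\mathcal K^p$ away from $p$, which we choose so that $\eta\circ\det$ is trivial on it. Inserting an element of $\mathbf H(\R)$ within distance $\varrho$ of the identity changes the integral by $O(\varrho Y)$. Averaging over all these insertions gives
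\[
I(f^\flat;b,Y)=\int_{[\mathbf H]}\Phi(hh_q)\Psi(h)\,dh+O(\varrho Y),
\]
where $\Psi\ll\varrho^{-3}$ is a probability density. Both $\Phi$ and $\Psi$ are right $\mathcal K_p$-invariant, and $\Phi\ll1$.

On the orthogonal complement of the characters in $L^2([\mathbf H])$, the matrix coefficients of $h_q$ between $\mathcal K_p$-invariant unit vectors are $O(q^{-1/4})$. This follows from the Jacquet--Langlands correspondence \cite{JL} and the bound $7/64$ towards the Ramanujan conjecture \cite{KS}; see \cite[Section 9]{V}. The characters of $[\mathbf H]$ are the $\omega\circ\det$ with $\omega^2=1$. Such a character is orthogonal to $\Psi$ unless $\omega$ is trivial on the norms from $\A_K^\times$, that is, unless $\omega\in\{1,\eta\}$. In these two cases its integral against $\Psi$ is $1$. Since $\eta(\det h_q)=\eta(q)$, the characters contribute $\mathcal P_{\eta(q)}(Y)$. We conclude by taking $\varrho=q^{-1/16}$.
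\end{proof}

The relation between such periods and base change goes back to Harder, Langlands and Rapoport \cite{HLR}. We need only its easy direction.

\begin{lemma}\label{lem:distinguished}
If $\pi\not\simeq\pi^\sigma$, then $\mathcal P_\pm(Y)=0$ for all $Y$.
\end{lemma}

\begin{proof}
Otherwise $\pi$ carries a non-zero linear form that transforms under $\mathbf H(\A)$ by $1$ or by $\eta\circ\det$. Let $\ell=\mathfrak l\overline{\mathfrak l}$ be a split prime. Then $\eta$ is trivial on $\Q_\ell^\times$, and $\mathbf H(\Q_\ell)$ is conjugate to the diagonal in $PGL_2(\Q_\ell)^2$. Hence $\pi_{\overline{\mathfrak l}}\simeq\pi_{\mathfrak l}^\vee\simeq\pi_{\mathfrak l}$. At an inert prime, every unramified representation is Galois invariant. Strong multiplicity one gives $\pi\simeq\pi^\sigma$.
\end{proof}

\section{Averages over $p$-adic circles}\label{sec:circles}
Let $P>1$ be a power of $p$, and put $R\coloneqq P^2$. Call a function $F:\OO/R\OO\to[-1,1]$ \emph{oscillating} if it has mean zero on every class modulo $R/p$. Equivalently, only primitive $\xi$ occur in its expansion in the characters $x\mapsto e_R(\Tr\xi x)$.

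The following is a $p$-adic local smoothing estimate. Its proof adapts the $L^4$-argument of Mockenhaupt, Seeger and Sogge \cite{MSS}, and discards nearly parallel directions as in \cite{BoG}.

\begin{prop}\label{prop:circles}
Let $F$ be oscillating and $H\geq1$. The number of $(c,\rho)\in\OO/R\OO\times(\Z/R\Z)^\times$ such that
\[
\Big|\int_\Theta F(c+\rho\theta)\,d\theta\Big|\geq\frac1H
\]
is $O(H^8R^{7/4})$.
\end{prop}

\begin{proof}
From now on $\theta,\theta'$ run over a set of representatives for $\Theta$ modulo $P$, which has $\asymp P$ elements. Modulo $R$, the elements of $\Theta$ above $\theta$ are the $\theta(1+\iota Pt)$ with $t\in\Z/P\Z$. Put
\[
F_\theta(x)\coloneqq\E_tF(x+\iota\theta Pt),\qquad U_\theta(c,\rho)\coloneqq F_\theta(c+\rho\theta).
\]
For $\rho$ a unit, the integral in the statement is $\E_\theta U_\theta(c,\rho)$. We regard $U_\theta$ as a function on all of $\OO/R\OO\times\Z/R\Z$. The frequencies $\xi$ of $F_\theta$ are primitive and satisfy $\Tr(\iota\xi\theta)\equiv0\pmod P$. This means that
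\begin{equation}\label{eq:sector}
\xi\equiv x\overline\theta\pmod P\qquad\text{for some }x\in\Z_p^\times.
\end{equation}
A given $\xi$ satisfies \eqref{eq:sector} for at most two $\theta$.

Let $W$ be the power of $p$ with $6H^2\leq W<6pH^2$. We may assume $W\leq P$, since otherwise the claim is trivial. Call $(\theta,\theta')$ \emph{transverse} if $\theta'\not\equiv\pm\theta\pmod W$. The other pairs have proportion at most $3/W\leq1/(2H^2)$. On the set to be counted, we therefore have
\begin{equation}\label{eq:broad}
\mathcal B\coloneqq\sum_{(\theta,\theta')\text{ transverse}}U_\theta U_{\theta'}\gg P^2H^{-2}.
\end{equation}
The conjugate of $\theta\pm\theta'$ is a unit multiple of $\theta\pm\theta'$. So for a transverse pair each of these two elements has the form $p^j\cdot(\text{unit})$ with $p^j<W$, and one of them is a unit. We bound $\E\,\mathcal B^2$ in three steps.

\emph{Step 1: Almost orthogonality.} Suppose that the character $e_R(\Tr\xi c+\mu\rho)$ occurs in $U_\theta U_{\theta'}$ for a transverse pair. By \eqref{eq:sector}, there are $x,x'\in\Z_p^\times$ with $\xi\equiv x\overline\theta+x'\overline{\theta'}$ and $\mu\equiv2x+2x'$ modulo $P$. Then $v\coloneqq2\xi-\mu\overline\theta$ satisfies
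\[
v\equiv2x'(\overline{\theta'}-\overline\theta),\qquad\theta\theta'v\equiv-\overline v\pmod P.
\]
Thus $v=p^j\cdot(\text{unit})$ with $p^j<W$, and $\xi,\mu,\theta$ determine $\theta'$ modulo $P/p^j$. Each character therefore occurs in $O(WP)$ terms of $\mathcal B$, and Parseval's identity gives
\[
\E\,\mathcal B^2\ll WP\sum_{(\theta,\theta')\text{ transverse}}\E\,U_\theta^2U_{\theta'}^2.
\]

\emph{Step 2: Transversality.} Put $E_\theta(x)\coloneqq\E_{z\in\OO/P\OO}F_\theta(x+Pz)^2$. The function $z\mapsto F(x+Pz)$ on $\OO/P\OO$ has only primitive frequencies, and $z\mapsto F_\theta(x+Pz)$ is its projection to the frequencies \eqref{eq:sector}. Hence
\begin{equation}\label{eq:energy}
\sum_\theta E_\theta(x)\leq2\qquad\text{for all }x.
\end{equation}
As functions of $c$, $U_\theta^2$ is invariant under $\iota\theta P\Z_p$, and $U_{\theta'}^2$ is invariant under $\iota\theta'P\Z_p$. On each coset of the sum of these two groups, the mean of the product is therefore the product of the means. For a transverse pair this sum has index less than $W$ in $P\OO_p$, because $\theta\overline{\theta'}-\overline\theta\theta'$ is a unit times $(\theta-\theta')(\theta+\theta')$. So the second mean is at most $WE_{\theta'}(c+\rho\theta')$. Averaging over the cosets, we get
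\[
\E\,\mathcal B^2\ll W^2P\;\E_{c,\rho}\Big(\sum_\theta E_\theta(c+\rho\theta)\Big)^2.
\]

\emph{Step 3: A Kakeya-type bound.} The $E_\theta$ are functions modulo $P$. By Parseval's identity, the last average equals
\[
\sum_{\xi\in\OO/P\OO}\ \sum_{\mu\in\Z/P\Z}\Big|\sum_{\Tr\xi\theta\equiv\mu\ (\mathrm{mod}\ P)}\widehat{E_\theta}(\xi)\Big|^2.
\]
Let $\xi$ have additive order $Q$. The inner condition depends only on $\theta$ modulo $Q$. Detecting it with additive characters and using \eqref{eq:conic}, we see that it holds for $\ll\sum_{Q'\mid Q}(Q')^{1/2}\ll Q^{1/2}$ classes $\vartheta$ modulo $Q$. By Cauchy--Schwarz, Parseval's identity and \eqref{eq:energy}, the sum is
\[
\ll\sum_{Q\mid P}Q^{1/2}\sum_{\vartheta}\E_x\Big(\sum_{\theta\equiv\vartheta\ (\mathrm{mod}\ Q)}E_\theta(x)\Big)^2\ll P^{1/2}.
\]

Altogether $\E\,\mathcal B^2\ll H^4P^{3/2}$. So \eqref{eq:broad} holds for a proportion $O(H^8P^{-5/2})$ of the $R^3$ pairs $(c,\rho)$.
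\end{proof}

We restate this in terms of Hermitian matrices $h=\smat AB{\overline B}C$, with $A,C\in\Z$ and $B\in\OO$. Write
\[
h(u)\coloneqq(1,u)\,h\,(1,u)^*=A+\Tr(\overline Bu)+C\N u.
\]
For an integer $D$ prime to $p$, let $\mathcal H_D$ be the set of such $h$ modulo $R$ with $\det h\equiv D$ and $p\mid C$. For $h\in\mathcal H_D$ the entry $B$ is a unit, so $h(u)\equiv0\pmod R$ has exactly $R$ solutions.

\begin{lemma}\label{lem:hermitian}
Let $F$ be oscillating and $H\geq1$. Uniformly in $D$, there are $O(H^8R^{7/4})$ elements $h\in\mathcal H_D$ with $|\E_{u:\,h(u)\equiv0}F(u)|\geq1/H$.
\end{lemma}

\begin{proof}
Fix representatives for $\OO/p\OO$, and fix $\alpha\in\OO_p^\times$ with $\N\alpha=-D$. For $h$ as in the statement, there is a representative $u_0$ such that the solutions $u\equiv u_0\pmod p$ contribute at least $R/(p^2H)$ in absolute value to $\sum F(u)$. Let $u_1$ represent $u_0-1/\overline B$. Then $A_1\coloneqq h(u_1)\equiv-2\pmod p$ is a unit. There are $O(1)$ pairs $(u_0,u_1)$, so we may fix one.

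The map $u\mapsto x\coloneqq1/(\alpha(u-u_1))$ is a bijection from the class of $u_0$ onto a class modulo $p$, and it preserves congruences modulo $R/p$. Transport $F$ along this map and extend it by zero. The result is an oscillating function. Put $B_1\coloneqq B+Cu_1$, so that $A_1C-\N B_1\equiv D$. Completing the square shows that $h(u)\equiv0$ is equivalent to
\[
\N(x-c)\equiv\rho^2\pmod R,\qquad c\coloneqq-\frac{\overline{B_1}}{\alpha A_1},\quad\rho\coloneqq\frac1{A_1}.
\]
The pair $(c,\rho)$ determines $h$, so the claim follows from Proposition \ref{prop:circles}.
\end{proof}

\section{Counting Hermitian matrices}\label{sec:counting}

\begin{lemma}\label{lem:count}
Let $p\nmid D$ and $Z\geq R^{30}$. Each class in $\mathcal H_D$ contains $O(Z^{2+\eps}R^{-3})$ integral Hermitian matrices of determinant $D$ with $|A|,|B|,|C|\leq Z$. The bound is uniform in $D$.
\end{lemma}

\begin{proof}
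Let $(A_0,B_0,C_0)$ represent the class. By the divisor bound, each value of $A$ gives $O(Z^{1+\eps})$ solutions of $\N B=AC-D$. For $A\neq0$ write $|A|=c_1c_2$, where $c_2$ is the largest divisor of $A$ prime to $2pd_K$. There are $O(ZR^{-3})$ values of $A$ with $|A|\leq ZR^{-3}$ or $c_1>R^4$, and we may discard them.

Fix one of the remaining $A$. For all $c\geq1$ and $m$, the congruence $\N B\equiv m\pmod c$ has $O(c^{1+\eps})$ solutions. Indeed, we may take $|B|\ll c$, which leaves $O(c)$ values for $\N B$. If $p^j$ exactly divides $A$, then $B\equiv B_0\pmod R$ and $\N B\equiv AC_0-D\pmod{p^jR}$. As $B_0$ is a unit, Hensel's lemma leaves at most $p^j$ classes modulo $p^jR$. Hence $B$ lies in one of $O(c_1^{1+\eps})$ classes modulo $c_1R$, and satisfies $\N B\equiv-D\pmod{c_2}$.

Majorize the condition $|B|\leq Z$ by $\Omega(B/Z)$, where $\Omega\geq0$ is a Schwartz function with compactly supported Fourier transform. Apply Poisson summation modulo $|A|R$. The zero frequency contributes $O(Z^{2+\eps}|A|^{-1}R^{-2})$. The other frequencies $\nu\in\mathfrak d^{-1}$ satisfy $|\nu|\ll R$, and by Lemma \ref{lem:conic} their complete sums modulo $c_2$ are $O(Z^{1/2+\eps}R)$. They contribute
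\[
\ll c_1^{1+\eps}\cdot\frac{Z^2}{(|A|R)^2}\cdot R^2\cdot Z^{1/2+\eps}R\ll R^{11}Z^{1/2+2\eps}.
\]
Summing over $A\equiv A_0\pmod R$ with $ZR^{-3}<|A|\leq Z$ proves the lemma.
\end{proof}

\section{Bounding $J(\phi;b,Y)$}\label{sec:bounding}
From now on we take
\[
R\coloneqq p^{2\lfloor k/2000\rfloor}\asymp q^{1/1000},\qquad q_0\coloneqq q/R,\qquad H\coloneqq R^{1/224}.
\]
The goal of this section is the following estimate.

\begin{prop}\label{prop:key}
Let $\phi$ be a test function and $1\ll Y\leq q^{2/3}$. Suppose that there are coprime integers $r,s$ with $p\nmid s$ and $r+sb\equiv0\pmod q$ such that
\[
Z\coloneqq\max(|r|/Y,|s|Y)\quad\text{satisfies}\quad R^{30}\leq Z\leq q^{1/2}R^{1/16}.
\]
Then $J(\phi;b,Y)\ll q^\eps/H$.
\end{prop}

We may assume that $\phi$ takes values in $[-1,1]$. Write $\Gamma\coloneqq\Gamma_0(M)$ and $D\coloneqq rs$, and note that $p\nmid D$.

\subsection{Grouping the points into circles}
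Let $\mathcal C\subset\OO$ represent the solutions of $\N z\equiv b\pmod{q_0}$, so that $|\mathcal C|\asymp q_0$. For $z\in\mathcal C$ put
\[
m_z\coloneqq\mat1z0{q_0},\qquad g_z\coloneqq\frac{m_za(Y)}{\sqrt{q_0Y}}\in SL_2(\C),
\]
and
\begin{equation}\label{eq:hz}
h_z\coloneqq\frac{m_z\diag(r,s)m_z^*}{q_0}=g_z\diag(r/Y,sY)g_z^*=\mat{(r+s\N z)/q_0}{sz}{s\overline z}{sq_0}.
\end{equation}
The matrix $h_z$ is integral of determinant $D$, and its reduction lies in $\mathcal H_D$. For $g\in SL_2(\C)$ and $h\in\mathcal H_D$ define
\[
F_g(u)\coloneqq\phi\Big(\mat1u0Rg\Big),\qquad\mathcal A(g,h)\coloneqq\E_{u:\,h(u)\equiv0\ (\mathrm{mod}\ R)}F_g(u).
\]
Each $F_g$ is oscillating by \eqref{eq:depleted}. Since $q_0h_z(u)=r+s\N(z+q_0u)$, we have
\begin{equation}\label{eq:grouped}
J(\phi;b,Y)=\E_{z\in\mathcal C}\,\mathcal A(g_z,h_z).
\end{equation}

Let $\gamma=(\gamma_{ij})\in\Gamma$. As $p\mid\gamma_{21}$, the map $u\mapsto u'\coloneqq(\gamma_{12}+u\gamma_{22})/(\gamma_{11}+u\gamma_{21})$ permutes $\OO/R\OO$. One checks that $\smat1u0R\gamma\in\Gamma\smat1{u'}0R$, and that $(\gamma h\gamma^*)(u)$ is a unit times $h(u')$. Therefore
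\begin{equation}\label{eq:invariance}
\mathcal A(\gamma g,\gamma h\gamma^*)=\mathcal A(g,h).
\end{equation}

\subsection{Non-escape of mass}

\begin{lemma}\label{lem:cusp}
For all but $O(q^\eps q_0H^{-2})$ elements $z\in\mathcal C$, there is $\gamma_z\in\Gamma$ with $\|\gamma_zg_z\|\ll H$.
\end{lemma}

\begin{proof}
By reduction theory, $\gamma_z$ exists unless the lattice $\OO^2g_z$ has a non-zero vector of length at most $1/H$. Such a vector has the form $(q_0Y)^{-1/2}(Yv_1,v_2)$, where
\[
v_2\equiv zv_1\pmod{q_0},\qquad\N v_1\leq\frac{q_0}{YH^2},\qquad\N v_2\leq\frac{q_0Y}{H^2}.
\]
Here $v_1\neq0$, because $Y<q_0$. Write $v_1=p^jv_1'$ with $v_1'$ primitive. Then $p^j<q_0$ and $v_2=p^jv_2'$, with $v_2'\equiv zv_1'$ and $\N v_2'\equiv b\N v_1'$ modulo $q_0/p^j$. There are $O(q_0Y^{-1}H^{-2}p^{-2j})$ choices for $v_1'$. Each leaves $O(Y)$ values for $\N v_2'$, and so $O(q^\eps Y)$ choices for $v_2'$.

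The element $v_1'$ is a unit at some prime above $p$. Together with $z\overline z\equiv b$, this shows that $v_1',v_2'$ determine $z$ modulo $q_0/p^j$. That leaves $p^j$ choices for $z$, and we finish by summing over $j$.
\end{proof}

Let $\mathcal C'$ be the set of $z$ for which $\gamma_z$ exists, and put $h_z'\coloneqq\gamma_zh_z\gamma_z^*$. By \eqref{eq:hz}, the entries of $h_z'$ are $O(H^2Z)$.

\subsection{Counting coincidences}
The next lemma is our version of Linnik's basic lemma; compare \cite{EMV}.

\begin{lemma}\label{lem:pairs}
The number of pairs $z,z'\in\mathcal C'$ with $h_z'=h_{z'}'$ is $O\big(q^\eps(q_0+H^4q_0^2Z^{-2})\big)$.
\end{lemma}

\begin{proof}
Given such a pair, put $\gamma\coloneqq\gamma_z^{-1}\gamma_{z'}$ and $U\coloneqq q_0m_z^{-1}\gamma m_{z'}$. The matrix $U$ has entries in $\OO$ and determinant $q_0^2$, and $U\diag(r,s)U^*=q_0^2\diag(r,s)$. Since $(r,s)=1$, it follows that
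\[
U=\mat u{-r\overline v}{sv}{\overline u},\qquad u,v\in\OO,\qquad\N u+D\N v=q_0^2.
\]
The matrix $q_0^{-1}a(Y)^{-1}Ua(Y)=(\gamma_zg_z)^{-1}\gamma_{z'}g_{z'}$ has entries $O(H^2)$. Hence $|u|\ll H^2q_0$ and $|v|\ll H^2q_0/Z$. Let $p^j\leq q_0$ be the largest power of $p$ dividing $U$. Choosing first $v$ and then $u$, we find that the number of $U$ with given $j$ is
\[
\ll q^\eps\big(1+H^4q_0^2Z^{-2}p^{-2j}\big).
\]

We claim that each $U$ comes from $O(p^j)$ pairs. The identity $m_zU=q_0\gamma m_{z'}$ shows that $z$ and $U$ determine the lattice $\OO^2m_{z'}$, and hence $z'$. This proves the claim if $p^j=q_0$. Otherwise, the same identity shows that the first row of $U/p^j$ is congruent to $-z$ times the second row modulo $q_0/p^j$. By its shape, $U/p^j$ is non-zero modulo every prime above $p$, so the same holds for its second row. Thus $U$ determines $z$ modulo $q_0/p^j$, which proves the claim. Summing over $j$ gives the lemma.
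\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
For a left-invariant metric on $SL_2(\C)$, the region $\|g\|\ll H$ has volume $O(H^4)$. It can be covered by $O(H^{10})$ balls of radius $1/H$. Call $h$ \emph{bad} if $|\mathcal A(g,h)|\geq1/H$ for the center $g$ of one of these balls. Since $\phi$ is Lipschitz, \eqref{eq:invariance} shows that $\mathcal A(g_z,h_z)\ll1/H$ whenever $z\in\mathcal C'$ and $h_z'$ is not bad.

By Lemma \ref{lem:hermitian}, there are $O(H^{18}R^{7/4})$ bad classes in $\mathcal H_D$. By Lemma \ref{lem:count}, they contain $O(q^\eps H^{22}Z^2R^{-5/4})$ matrices of determinant $D$ with entries $O(H^2Z)$. Let $\mathcal N$ be the number of $z\in\mathcal C'$ for which $h_z'$ is bad. Cauchy--Schwarz, Lemma \ref{lem:pairs} and the hypothesis $Z^2\leq q_0R^{9/8}$ give
\[
\mathcal N^2\ll q^\eps H^{22}Z^2R^{-5/4}\big(q_0+H^4q_0^2Z^{-2}\big)\ll q^\eps H^{26}R^{-1/8}q_0^2=q^\eps q_0^2H^{-2}.
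\]
The proposition now follows from \eqref{eq:grouped} and Lemma \ref{lem:cusp}.
\end{proof}

\section{Completing the proofs of Theorems \ref{thm:main} and \ref{thm:sums}}\label{sec:completing}
Fix an algebraic $b\in\Z_p^\times$, on which implied constants may now depend. If $b$ is irrational, the $p$-adic subspace theorem \cite[Section 7.2]{BG} gives
\begin{equation}\label{eq:roth}
|r|\,|s|\,|r+sb|_p\gg_\eps\max(|r|,|s|)^{-\eps}\qquad(r,s\in\Z\setminus\{0\}).
\end{equation}
Indeed, the exceptions lie on finitely many rational lines, and on each of these the left-hand side is bounded below.

\subsection{Choosing the determinant}

\begin{prop}\label{prop:combined}
Let $f$ be admissible and $Y\geq1$. If $b\notin\Q$, or if $Y\geq q^{1/25}$, then $I(f^\flat;b,Y)\ll q^{-2\delta}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:classical}, after rescaling $b$ and $Y$, it suffices to bound $J(\phi;b,Y)$ for $Y\gg1$, with $Y\gg q^{1/25}$ in the rational case. Lemma \ref{lem:high} handles $Y\geq q^{1/2}R^{1/40}$, so assume that $Y$ is smaller. As $H\asymp q^{1/224000}$, it is enough to find $r,s$ as in Proposition \ref{prop:key}.

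Consider the lattice $\Lambda\coloneqq\{(r,s)\in\Z^2:r+sb\equiv0\pmod q\}$ with the norm $\max(|r|/Y,|s|Y)$. It has a basis $v_1,v_2$ attaining the successive minima $\mu_1\leq\mu_2$, and $\mu_1\mu_2\asymp q$.

Suppose first that $\mu_1\geq q^{1/2}R^{-1/20}$. Then $q^{1/2}\ll\mu_2\ll q^{1/2}R^{1/20}$. Since $\Lambda$ contains a vector with $s=1$, one of $v_2$ and $v_1+v_2$ has $p\nmid s$. This vector is primitive in $\Lambda$, so its coordinates are coprime. Its norm lies in $[\mu_2,2\mu_2]$, and it has the required properties.

Suppose next that $\mu_1<q^{1/2}R^{-1/20}$, and write $v_1=(r,s)$. Then $|r|<qR^{-1/40}$ and $|s|\ll q^{1/2}$, so neither coordinate vanishes. Moreover $|rs|<qR^{-1/10}$. For irrational $b$ and large $q$ this contradicts \eqref{eq:roth}. If $b=-r_0/s_0$ in lowest terms, then $rs_0-sr_0$ is a multiple of $q$ of absolute value less than $q$. So $v_1$ is an integer multiple of $(r_0,s_0)$. The norm of $(r_0,s_0)$ is at most $\mu_1$ and at least $Y\geq R^{30}$, so this vector has the required properties.
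\end{proof}

\subsection{Proof of Theorem \ref{thm:sums}}
Suppose that $b\notin\Q$ or $\pi\not\simeq\pi^\sigma$. Propositions \ref{prop:closed} and \ref{prop:combined} and Lemma \ref{lem:distinguished} give $I(f^\flat;b,Y)\ll q^{-2\delta}$ for every admissible $f$ and all $Y\geq1$. Lemma \ref{lem:reflect} extends this to all $Y>0$. By Lemma \ref{lem:unfold} we get $\mathcal S(X)\ll q^{-2\delta}$, which proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Choose $V$ whose Mellin transform satisfies $\widetilde V(1/2)=(1-1/p)^{-1}$. For $\re s$ large, \eqref{eq:mellin} gives
\[
\int_0^\infty\mathcal S(X)X^{1/2-s}\frac{dX}X=\Big(1-\frac1p\Big)\widetilde V(s)\,\E_\chi\,\frac{\tau(\overline\chi)^2}q\chi(b)L(s,\pi\otimes\chi).
\]
The function $\mathcal S(X)$ vanishes for small $X$, and is $O_q(X^{-1/2})$ by Lemmas \ref{lem:unfold}--\ref{lem:high}. So the identity extends to $\re s>0$, and
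\[
\mathcal M(q,b)=\int_0^\infty\mathcal S(X)\frac{dX}X.
\]
By Lemmas \ref{lem:unfold} and \ref{lem:reflect}, $\eta(q)\mathcal M(q,b)$ is thus a fixed linear combination of integrals
\begin{equation}\label{eq:last}
\int_1^\infty I(f^\flat;b',Y)\frac{dY}Y,
\end{equation}
where each $f$ is a fixed admissible vector and each $b'$ is a fixed rational multiple of $b^{\pm1}$.

The range $Y\geq q$ contributes $O(q^{-1/2})$ to \eqref{eq:last}, by Lemmas \ref{lem:classical} and \ref{lem:high}. If $b$ is irrational, the remaining range contributes $O(q^{-2\delta}\log q)$ by Proposition \ref{prop:combined}, and we are done.

Now let $b$ be rational. Propositions \ref{prop:closed} and \ref{prop:combined} show that \eqref{eq:last} equals
\[
\int_1^{q^{1/25}}\mathcal P_{\eta(q)}(Y)\frac{dY}Y+O(q^{-2\delta}\log q).
\]
The functions $\mathcal P_\pm$ do not depend on $q$. Given a large $Y$, choose a power $q'$ of $p$ with $\eta(q')=\eta(q)$ and $q'\leq Y^{25}<p^2q'$. Comparing the two propositions at the modulus $q'$ gives $\mathcal P_{\eta(q)}(Y)\ll Y^{-50\delta}$. Hence \eqref{eq:last} equals
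\[
\int_1^\infty\mathcal P_{\eta(q)}(Y)\frac{dY}Y+O(q^{-\delta}).
\]
This integral depends on $q$ only through $\eta(q)$, and it vanishes unless $\pi\simeq\pi^\sigma$ by Lemma \ref{lem:distinguished}. \qed

\end{document}
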